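\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}{Question}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\w}{\mathrm{w}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Critical edge statistics]{Critical edge statistics for large non-Hermitian random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Liu and Wang found a critical point process for products of $M\asymp N$ Ginibre matrices of size $N$, and conjectured that it governs the crossover in non-Hermitian random band matrices. We study this crossover at the spectral edge, for periodic $n\times n$ band matrices with independent, phase-invariant, subgaussian entries. If the band lies on one side of the diagonal, the conjecture holds: at bandwidth $W\asymp n^{1/2}$ the edge eigenvalues converge to the Liu--Wang process, whatever the profile and the entry law. If the band is centered, it fails: at $W\asymp n^{3/4}$ they converge to a new universal process. This process depends only on the diffusion constant and the drift of the profile, and we construct it from coupled critical products.
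\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Products of random matrices}
Consider the product of $M$ independent $N\times N$ complex Ginibre matrices with entry variance $1/N$. Liu and Wang \cite{LW} showed that its local eigenvalue statistics change from Ginibre to Gaussian as $M/N$ grows. If $M/N\to\gamma\in(0,\infty)$, the points $v=\log z+\gamma/4$, with $z$ an eigenvalue and $-\pi<\Im v\le\pi$, converge to the determinantal process with kernel
\begin{equation}\label{LWker}
\frac{1}{\sqrt{2\pi^3\gamma}}\,e^{-\frac1{2\gamma}(|v_1|^2+|v_2|^2+v_1^2+\bar v_2^2)}\sum_{j\ge0}e^{-\frac12\gamma j^2-(v_1+\bar v_2)j};
\end{equation}
see \cite[Theorem 1.2]{LW}. We write $\mathrm{LW}_\gamma$ for the $2\pi i$-periodic extension of this process to $\C$.

The $M$-th roots of these eigenvalues form the spectrum of a cyclic block matrix of size $n=MN$ and bandwidth $N$. The critical regime is $N\asymp\sqrt n$. This led to the conjecture \cite[Section 5.2]{LW} that the critical product statistics describe the crossover in non-Hermitian band matrices in general.

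\subsection{Local statistics of band matrices}
For Hermitian band matrices, Sodin \cite{Sodin} located the edge transition at $W\asymp n^{5/6}$. Liu and Zou \cite{LZ} extended the theory by comparing the Markov chains defined by the variance profiles.

In the non-Hermitian case, edge universality for i.i.d.\ entries is due to Cipolloni, Erd\H{o}s and Schr\"oder \cite{CES}. For band matrices one knows the circular law \cite{Han1,HS}, the first-order bound on the spectral radius \cite{HL}, and the bulk behavior of characteristic polynomials near $W\asymp\sqrt n$ \cite{SS}. The closest work is that of Han \cite{Han2}, who obtained the Ginibre--Poisson crossover in the bulk for a Gaussian block tridiagonal model. He lists the edge, non-Gaussian entries and the relation to products as open problems.

\subsection{Problem statement--the edge crossover}
We ask which point process appears at the edge of a non-Hermitian band matrix of critical width. The edge window has size $n^{-1/2}$, so it is probed by powers of order $\sqrt n$. In $\sqrt n$ steps of size $W$, a one-sided random walk travels a distance $Wn^{1/2}$ and a centered one travels $Wn^{1/4}$. Setting these equal to $n$ suggests two critical widths, $n^{1/2}$ and $n^{3/4}$. We prove a limit theorem at each.

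\subsection{Main results}
Let $H=(\sqrt{S_{xy}}\,\xi_{xy})_{x,y\in\Z_n}$, where the $\xi_{xy}$ are independent and, for a constant $\kappa\ge1$,
\begin{equation}\label{entries}
e^{i\theta}\xi_{xy}\overset{d}{=}\xi_{xy}\ \ (\theta\in\mathbb R),\qquad \E|\xi_{xy}|^2=1,\qquad \E|\xi_{xy}|^{2m}\le\kappa^{m-1}m!\ \ (m\ge1).
\end{equation}
Complex Gaussians and uniform phases are examples. For a band matrix, $S_{xy}=\sum_{j\equiv y-x}s(j)$, where $s=s_n$ is a probability on $\Z$ with
\begin{equation}\label{band}
s(j)=0\ \text{ for }|j|>C_0W,\qquad \sum_j|s(j+1)-s(j)|\le C_0/W .
\end{equation}
Let $\mathfrak m_n$ and $\sigma_n^2$ be the mean and variance of $s$.
\begin{quote}
{\bf Model A}: $s(j)=0$ for $j\le0$, and $n/\mathfrak m_n^2\to\gamma\in(0,\infty)$.

{\bf Model B}: $\sigma_n^2/n^{3/2}\to\delta\in(0,\infty)$ and $\mathfrak m_n/\sqrt n\to\alpha\in\mathbb R$.
\end{quote}
Thus $W\asymp n^{1/2}$ in Model A and $W\asymp n^{3/4}$ in Model B.

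Put $L=\sqrt n$. Let $\Xi_n$ consist of all $\zeta\in\C$ such that $e^{\zeta/L}$ is an eigenvalue of $H$, with multiplicity. Locally this is the spectrum near $1$, magnified by $\sqrt n$. By \eqref{entries}, every point of the unit circle gives the same law. Convergence of point processes means convergence in distribution for the vague topology. For a Ginibre matrix, $\Xi_n$ converges to the Ginibre edge process \cite{BS}.

\begin{thm}\label{thmA}
In Model A, the points $\sqrt\gamma\,\zeta+\gamma/4$, $\zeta\in\Xi_n$, converge to $\mathrm{LW}_\gamma$.
\end{thm}

\begin{thm}\label{thmB}
In Model B, $\Xi_n$ converges to a point process $\Xi_{\delta,\alpha}$ whose law depends only on $\delta$ and $\alpha$. It is not the Ginibre edge process. It is not periodic in the imaginary direction, so it is not a rescaling of any $\mathrm{LW}_\gamma$.
\end{thm}

The new process can still be built from critical products. Let $\Pi$ be a product of $r$ Ginibre matrices as above, with $r/N\to\tau\in(0,\infty)$. By \cite{LWW}, the logarithms of the eigenvalues of $\Pi^*\Pi/N$ converge to a determinantal process. Denote the exponentials of its points by $\pi_1\ge\pi_2\ge\cdots$.

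For an integer $B$ put $\lambda_B=B^{3/2}$. Let $Q_B$ be the transition matrix on $\Z_B$ with step $\lfloor BX+U\rfloor$, where $X$ is normal with mean $\alpha/\lambda_B$ and variance $\delta/\lambda_B$, and $U$ is independent and uniform on $[0,1]$. For $0<h\le1/\lambda_B$, put $P=(1-h\lambda_B)I+h\lambda_BQ_B$. Take independent copies $\pi^{(b)}$, $b\in\Z_B$, of the sequence above with $\tau=Bh^2$. With independent standard complex Gaussians $g$, define
\begin{equation}\label{Tdef}
\mathbf T_{B,h}=\Big(\sqrt{P_{bb'}\,\pi^{(b')}_{a'}}\;g_{(b,a),(b',a')}\Big)_{(b,a),(b',a')\in\Z_B\times\mathbb N}.
\end{equation}
Traces of its powers are limits in probability along finite sections. For $\psi\in C_c^\infty(0,\infty)$ write $\hat\psi(\zeta)=\int\psi(u)e^{u\zeta}du$.

\begin{thm}\label{thmC}
For $\psi_1,\dots,\psi_d\in C_c^\infty(0,\infty)$, as $h\to0$ and then $B=2^k\to\infty$,
\[
\Big(h\sum_{m\ge1}\psi_i(mh)\Tr\mathbf T_{B,h}^m\Big)_{i\le d}\longrightarrow\Big(\int\hat\psi_i\,d\Xi_{\delta,\alpha}\Big)_{i\le d}
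\]
in distribution. These laws characterize $\Xi_{\delta,\alpha}$ among point processes that satisfy the intensity bound \eqref{intensity}.
\end{thm}

The proofs use no Hermitization. By Poisson summation,
\begin{equation}\label{fpsi}
f_\psi:=\frac1L\sum_k\psi(k/L)\Tr H^k=\int\hat\psi\,d\Xi_n .
\end{equation}
Section \ref{sec2} shows that the law of these polynomials is controlled by the Green function of $S$. Section \ref{sec3} bounds the number of eigenvalues near the edge and deduces that the $f_\psi$ determine the limit. Section \ref{sec4} proves the theorems by deforming $S$ into profiles made of products. Section \ref{sec5} treats the limit $\delta\to\infty$ and lists what remains open.

\section{Comparison of variance profiles}\label{sec2}

In this section and the next, a \emph{profile} $S$ is any nonnegative $n\times n$ matrix with row and column sums at most $1$, and $L$ is any number with $L\asymp\sqrt n$. We regard $S$ as a Markov chain with killing. For a walk $\omega=(x_0,\dots,x_k)$ put $|\omega|=k$ and $H^\omega=\prod_tH_{x_{t-1}x_t}$, and define $S^\omega$ likewise. Set
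\[
\vartheta(T)=\vartheta_S(T)=\max_{x,y}\sum_{1\le k\le T}(S^k)_{xy}.
\]
This is subadditive on the integers.

Call $S$ \emph{forward} if $S_{xy}\le C/L$, and $S_{xy}=0$ unless $y-x\in[1,CL]$ modulo $n$. Then $\vartheta(L)\le C/L$. Indeed, lift the chain to $\Z$. With probability at least $1/2$, a step is killed or exceeds $cL$. So the expected time in a window of length $CL$ is $O(1)$, and a given site is visited with probability $O(1/L)$. Only $O(1)$ lifts of a vertex are reachable in $L$ steps.

Call $S$ \emph{tame} if it is forward, or if $L\vartheta(\epsilon L)\le\eta$ for a fixed $\epsilon>0$. Here $\eta$ is a small constant that depends only on $\kappa$ and on the finitely many test functions and moments in use. Other constants may depend on $\epsilon$.

\subsection{Sums over walks}
For an array $m=(m_{xy})$ of edge multiplicities, put $d_x=\sum_ym_{xy}$ and $c(m)=\prod_xd_x!/\prod_{x,y}m_{xy}!$. By \eqref{entries}, the monomials $H^m$ are orthogonal and
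\begin{equation}\label{mono}
c(m)\,\E|H^m|^2\le S^m\prod_x\kappa^{(d_x-1)^+}d_x! .
\end{equation}
For a vector $\nu$ of visit counts, set $\w(\nu)=\prod_x(3\kappa)^{(\nu_x-1)^+}\nu_x!$. One more visit to $x$ multiplies $\w$ by at most $1+6\kappa\nu_x$. Let $\nu(\omega)$ count the interior visits $x_1,\dots,x_{k-1}$ of $\omega$.

\begin{lem}\label{khas}
Let $\sum_x\nu_x\le\ell$ and $1\le T\le K\le\ell$. If $24\kappa\ell\vartheta(T)\le1$, then for all $u,v$,
\[
\sum_{\omega:u\to v,\ 1\le|\omega|\le K}S^\omega\,\w(\nu+\nu(\omega))\le2^{\lceil K/T\rceil}\vartheta(K)\,\w(\nu).
\]
If instead $S$ is forward and $\ell=O(L)$, this holds with a constant in place of the power of $2$.
\end{lem}
\begin{proof}
Run the chain $X_t$ from $u$. Let $V_t$ be $6\kappa$ times the number of earlier visits to $X_t$, including those in $\nu$, and let $V_t=0$ after killing. The sum is at most
\[
\w(\nu)\,\E\sum_{k\le K}\mathbf 1_{X_k=v}\prod_{t<k}(1+V_t).
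\]
Insert $\prod_{t<k}(1+V_t)=1+\sum_{t<k}V_t\prod_{s<t}(1+V_s)$ and sum over $k>t$ by the Markov property. This gives the bound $\w(\nu)\vartheta(K)\,\E\prod_{t<K}(1+V_t)$.

In a block of $T$ steps, each of at most $2\ell$ earlier visits is repeated on average at most $\vartheta(T)$ times. So $\sum V_t$ over a block has conditional mean at most $1/2$. Now use Khas'minskii's argument \cite{Kh}: backward induction in $\prod(1+V_t)=1+\sum_tV_t\prod_{s>t}(1+V_s)$ shows that the product over a block has conditional mean at most $2$.

In the forward case use blocks of $cL$ steps. Within a block the chain does not repeat a vertex, and it visits vertices in cyclic order. So $V_t=V(X_t)$, where $V$ is fixed by the past and $\sum_yV(y)\le12\kappa\ell$. Expanding the product bounds its conditional mean by $\prod_y(1+V(y)\vartheta(cL))\le C$.
\end{proof}

\begin{lem}\label{moments}
Let $S$ be tame, and fix $r,R,p$. Let
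\[
\mathcal A=\sum a(\omega_1,\dots,\omega_r)H^{\omega_1}\cdots H^{\omega_r},\qquad |a|\le1,
\]
where $\omega_i$ runs over walks between prescribed vertices $u_i,v_i$, with $1\le|\omega_i|\le RL$. Then $\|\mathcal A\|_p\le CL^{-r/2}$. Moreover $\|f_\psi\|_p\le C$.
\end{lem}
\begin{proof}
Powers of $\mathcal A$ have the same form, so take $p=2$. A tuple with multiplicities $m$ is determined by the order of the exits from each vertex, and by the visit to $v_i$ at which $\omega_i$ stops. The number of such tuples is therefore at most
\[
c(m)\prod_i(d_{v_i}+r)\le C_r\,c(m)\prod_x2^{(d_x-1)^+}.
\]
The counts $d_x$ exceed the interior visit counts by $r$ in total. Orthogonality and \eqref{mono} thus give
\[
\E|\mathcal A|^2\le C_r\sum_{\omega_1,\dots,\omega_r}S^{\omega_1}\cdots S^{\omega_r}\,\w\big(\nu(\omega_1)+\dots+\nu(\omega_r)\big).
\]
Apply Lemma \ref{khas} to one walk at a time. Each gives a factor $C/L$.

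The power $f_\psi^r$ is a sum over $r$ closed walks, with coefficients $O(L^{-r})$. Given $m$, there are $O(L^r)$ choices of starting points. The same argument gives $\E|f_\psi|^{2r}\le CL^{-2r}L^r(n/L)^r\le C$.
\end{proof}

\subsection{The comparison estimate}
Fix $\psi_1,\dots,\psi_d$ and a smooth $F$ that is bounded together with all its derivatives. Put $\Phi=F(f_{\psi_1},\dots,f_{\psi_d})$, and let $Z(S)$ be $\E\Phi$ for Gaussian entries. Set
\[
\mu=1-1/L,\qquad \cE=L(I-\mu S),\qquad \cG=\cE^{-1}.
\]

\begin{prop}\label{compare}
If $S$ is tame, then $|\E\Phi-Z(S)|\le CL^{-1/2}$. If $S_t=(1-t)S^0+tS^1$ is tame uniformly in $t\in[0,1]$, then
\begin{align}
|Z(S^1)-Z(S^0)|&\le\frac CL\sum_{x,y}|S^1_{xy}-S^0_{xy}|,\label{crude}\\
|Z(S^1)-Z(S^0)|&\le C\int_0^1\|\dot\cG_t\|_{\HS}\,dt.\label{fine}
\end{align}
\end{prop}

The proof of \eqref{fine} applies a one-step equation, related to the $T$-equation of \cite{EKYY}, at both ends of a walk.

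\begin{proof}
{\bf Step 1: The entry law.} Replace the entries by Gaussians one at a time, as in Lindeberg's method. Mixed moments agree up to order three. The $j$-th derivative of $f_\psi$ in $H_{xy}$ is a sum over $j$ walks from $y$ to $x$ with bounded coefficients. This remains true when $H_{xy}$ is multiplied by a number in $[0,1]$.

By Lemma \ref{moments}, that derivative is $O(L^{-j/2})$ in $L^p$ if $x\ne y$. If $x=y$, some of the walks may be empty, but not all, and it is $O(L^{-1/2})$. Since $\max S\le C/L$, the Taylor remainders sum to at most
\[
C\sum_{x\ne y}S_{xy}^2L^{-2}+C\sum_xS_{xx}^2L^{-1/2}\le CL^{-1/2}.
\]

{\bf Step 2: Interpolation.} With $\phi(u)=u\psi(u)$, we have $\partial f_\psi/\partial H_{xy}=(A_\phi)_{yx}$, where $A_\phi=\sum_k\phi(k/L)H^{k-1}$. Gaussian integration by parts shows that $\frac d{dt}Z(S_t)$ is a finite sum of terms $\Tr(\dot S\tau)$, with
\[
\tau_{uv}=\E\big[\Upsilon\,(A_\phi)_{uv}\overline{(A_{\phi'})_{uv}}\big].
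\]
Here $\Upsilon$ is a second derivative of $F$ evaluated at the $f_{\psi_i}$, and $\phi,\phi'$ are two of the weights. Lemma \ref{moments} gives $|\tau_{uv}|\le C/L$, which proves \eqref{crude}.

Write $S=S_t$ and $\Gamma=(I-\mu S)\tau(I-\mu S)$. We claim that
\begin{equation}\label{Gamma}
|\Gamma_{yx}|\le CL^{-3}\quad(x\ne y),\qquad|\Gamma_{xx}|\le CL^{-2}.
\end{equation}
Then $\|\Gamma\|_{\HS}\le C/L$. Since $\Tr(\dot S\tau)=\mu^{-1}L\Tr(\dot\cG\Gamma)$, this yields \eqref{fine}.

{\bf Step 3: Proof of \eqref{Gamma}.} Fix $x\ne y$. Let $D$ be diagonal, with $D_{xx}=a$, $D_{yy}=b$ and all other entries $1$, where $a,b\in[-1,1]$. Redefine $\tau$ by replacing $H$ with $HD$ inside $\Upsilon$, and by putting $A_\phi=\sum_k\phi(k/L)(HD)^{k-2}H$. Thus interior visits to $x$ and $y$ get weights $a$ and $b$.

Changing the sign of column $x$ or column $y$ of $H$ shows that $\tau$ is even in $a$ and in $b$. Each derivative in $a$ or $b$ cuts a walk at one more visit to $x$ or $y$. By Lemma \ref{moments} and H\"older's inequality,
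\begin{equation}\label{ader}
|\partial_a^i\partial_b^j\tau_{uv}|\le CL^{-1-(i+j)/2},\qquad i,j\le2 .
\end{equation}

Let $\mathsf T$ replace both weights $\phi,\phi'$ by their translates $\phi^+=\phi(\cdot+1/L)$ and $\phi'^+$. Let $\mathsf S_r\tau=\tau D^2S$ and $\mathsf S_l\tau=SD^2\tau$. These three operations commute. They preserve evenness, and they preserve \eqref{ader} because $\max S\le C/L$.

We have $A_\phi=A_{\phi^+}DH=HDA_{\phi^+}$. At $a=0$, neither $\Upsilon$ nor $A_{\phi^+}D$ involves column $x$ of $H$. Averaging over that column gives
\[
((1-\mathsf{TS}_r)\tau)_{ux}=0\quad\text{at }a=0,\text{ for every }u.
\]
Likewise, averaging over row $y$ gives $((1-\mathsf{TS}_l)\tau)_{yv}=0$ at $b=0$, for every $v$. By evenness the first derivatives vanish there too.

Now use Taylor's formula and \eqref{ader}, and set $D=I$. With one parameter only, we find that all entries of $(1-\mathsf{TS}_r)\tau$ and $(1-\mathsf{TS}_l)\tau$ are $O(L^{-2})$. The $(y,x)$ entry of $(1-\mathsf{TS}_l)(1-\mathsf{TS}_r)\tau$ vanishes to second order on both axes, so it is $O(L^{-3})$. The diagonal entries of this matrix are $O(L^{-2})$ by the one-parameter bound.

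Finally put $\mathsf N=L(\mathsf T-\mu)$. By smoothness of the weights, $\mathsf N\tau$ and $\mathsf N^2\tau$ are finite sums of matrices of the same form as $\tau$, with bounded weights. At $D=I$,
\begin{multline*}
(1-\mu\mathsf S_l)(1-\mu\mathsf S_r)=(1-\mathsf{TS}_l)(1-\mathsf{TS}_r)\\+L^{-1}\mathsf N\big[\mathsf S_l(1-\mathsf{TS}_r)+\mathsf S_r(1-\mathsf{TS}_l)\big]+L^{-2}\mathsf N^2\mathsf S_l\mathsf S_r .
\end{multline*}
Applied to $\tau$, the last two terms have entries $O(L^{-3})$. This proves \eqref{Gamma}.
\end{proof}

The next lemma checks tameness along a segment. Write $\bar S=(S+S^{\mathsf t})/2$.

\begin{lem}\label{convex}
For $T\ge2$, we have $\vartheta_{S_t}(T)\le C\max_{i=0,1}\vartheta_{\bar S^i}(T)$.
\end{lem}
\begin{proof}
Write $G(S)=(I-(1-1/T)S)^{-1}$. The matrix $G(S_t)^{-1}$ has positive definite symmetric part $G(\bar S_t)^{-1}$. Hence
\[
|\langle u,G(S_t)v\rangle|^2\le\langle u,G(\bar S_t)u\rangle\langle v,G(\bar S_t)v\rangle .
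\]
By operator convexity, $G(\bar S_t)\le(1-t)G(\bar S^0)+tG(\bar S^1)$. For a subprobability vector $u$, subadditivity gives $\langle u,G(\bar S^i)u\rangle\le\|u\|_\infty+C\vartheta_{\bar S^i}(T)$. Take $u,v$ to be a row and a column of $S_t$, and use the entrywise bound $\sum_{1\le k\le T}S_t^k\le S_t+CS_tG(S_t)S_t$.
\end{proof}

\section{Counting eigenvalues near the edge}\label{sec3}

Call $S$ \emph{regular} if the following two conditions hold.
\begin{enumerate}
\item[(R1)] For some $W\ge cL$, we have $\max S\le C/W$, and each row of $S^2$ has at most $CW$ nonzero entries.
\item[(R2)] For some integer $K_0\in[1,L]$, no closed walk of positive weight is shorter than $K_0$, and $\vartheta(T)\le CT^{1/2}L^{-3/2}$ for $K_0\le T\le L$.
\end{enumerate}

\begin{prop}\label{count}
If $S$ is regular, then for all real $a$ and $u$,
\begin{equation}\label{intensity}
\E\,\Xi_n\{\Re\zeta>u,\ a\le\Im\zeta<a+1\}\le\begin{cases}C(1+u^2),&u\le0,\\ Ce^{-cu},&u\ge0.\end{cases}
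\end{equation}
\end{prop}

We use the second moment of $p(z)=\det(I-zH)$, as in \cite{BCG,HL,HS}. Near the unit circle this moment diverges because of short cycles, so we cancel those one scale at a time. Put $\Lambda_K=\sqrt{L/K}$. Below, $\sigma$ denotes a family of vertex-disjoint cycles, with $\#\sigma$ members and total length $|\sigma|$. Thus $p(z)=\sum_\sigma(-1)^{\#\sigma}H^\sigma z^{|\sigma|}$.

\subsection{Long cycles}
\begin{lem}\label{birthday}
For $K_0\le K\le L$ and $0\le R\le L$,
\[
\sum_{\sigma:\ \text{all lengths}\ \ge K}2^{\#\sigma}S^\sigma e^{2R|\sigma|/L}\le e^{C\Lambda_K+CR^2}.
\]
\end{lem}
\begin{proof}
Consider $h\le n$ independent random vertices whose laws have atoms at most $\beta\le1/2$. The occupation numbers $N_y$ are negatively associated \cite{DR}, so $\mathbb P(N_y\le1\text{ for all }y)\le\prod_y\mathbb P(N_y\le1)$. With $g_y=\E N_y$ we have $\mathbb P(N_y\le1)\le(1+g_y)e^{-g_y+2\beta g_y}$. Convexity of $g-\log(1+g)$ gives
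\begin{equation}\label{distinct}
\mathbb P(\text{all distinct})\le\exp\big(-h^2/4n+2\beta h\big).
\end{equation}

Cycles of length one occur only if $K=1$. They contribute a factor at most $e^{C\Tr S}\le e^{C\Lambda_1}$, and we discard them. Write the remaining sum as
\[
\sum_r\frac{2^r}{r!}\sum_{\omega_1,\dots,\omega_r}\prod_i\frac{S^{\omega_i}e^{2R|\omega_i|/L}}{|\omega_i|},
\]
over closed walks with all vertices distinct. Let $\ell$ be their total length. In a walk of length $k$, call the positions $1,3,\dots,2\lfloor k/2\rfloor-1$ free. At least $\ell/3$ positions are free. Given the other vertices, and before distinctness is imposed, the free vertices are independent. The one between $x$ and $x'$ has law $S_{xy}S_{yx'}/(S^2)_{xx'}$. Call this position good if $(S^2)_{xx'}\ge\varepsilon/W$, with $\varepsilon$ a small constant. Its law then has atoms $O(1/L)$.

Suppose at least half of the free positions are good. By \eqref{distinct} we gain a factor $e^{-c\ell^2/n+C\ell/L}$. Its product with $e^{2R\ell/L}$ is at most $e^{C(1+R^2)-\ell/L}$. What is left sums to at most
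\[
\exp\Big(2\sum_{k\ge K}e^{-k/L}\,\frac{\Tr S^k}k\Big)\le e^{C\Lambda_K},
\]
by (R2) and subadditivity on dyadic ranges of $k$.

Otherwise, insert a factor $\theta=2e^6$ for each bad position and $1/\theta$ for each good one. This can only increase the term. Then drop distinctness. The reweighted two-step matrix has entries at most $C\vartheta(K)$. By (R1) its row sums are at most $1/\theta+C\theta\varepsilon\le e^{-6}$. So closed walks of length $k$ have total weight at most $Cn\vartheta(K)e^{-3k}$. As $e^{2R/L}\le e^2$, this case contributes at most $\exp(Cn\vartheta(K)e^{-K})\le e^{C\Lambda_K}$.
\end{proof}

\subsection{Short cycles}
Put $K_i=2^iK_0$, $\Lambda_i=\Lambda_{K_i}$ and $\ell_i=c_0\Lambda_iL$. Let $[\,\cdot\,]_\ell$ truncate a power series in $z$ to degrees at most $\ell$. Define $P_0=p$ and, for $i\ge1$,
\[
P_i=\Big[p(z)\exp\sum_{k<K_i}\frac{z^k}k\Tr H^k\Big]_{\ell_i},\qquad
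U_i=\Big[\exp\sum_{K_{i-1}\le k<K_i}\frac{z^k}k\Tr H^k\Big]_{\ell_i}.
\]

\begin{lem}\label{L2}
Let $c_0$ be small and $\Lambda_*$ large. If $i\ge1$, $\Lambda_i\ge\Lambda_*$ and $0\le R\le\Lambda_i^2$, then
\[
\E|P_i(e^{R/L})|^2\le e^{C\Lambda_i+CR^2},\qquad\E|U_i(e^{R/L})|^2\le e^{C\Lambda_i}.
\]
The first bound also holds for $i=0$ and $0\le R\le L$.
\end{lem}
\begin{proof}
The case $i=0$ follows from Lemma \ref{birthday}. Let $i\ge1$ and drop the index from $K,\Lambda,\ell$. By (R2), $\ell\vartheta(K)\le Cc_0$ and $n\vartheta(K)^2\le C\Lambda^{-2}$. Give a closed walk $\omega$, or \emph{loop}, the mass $S^\omega/|\omega|$. Loops shorter than $K$ are called short. For them $e^{2R|\omega|/L}\le e^2$.

{\bf Step 1: Coefficients.} Let $b(m)$ be the coefficient of $H^m$ in $P_i$ before truncation. This series equals $\exp(-\sum_{k\ge K}z^k\Tr H^k/k)$. Its logarithm is supported on connected $m$ of size at least $K$. So $b(m)\ne0$ forces every component of $m$ to have size at least $K$.

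Let $q(m)\ge0$ be the coefficients of $\exp\sum_{k<K}\Tr H^k/k$. MacMahon's master theorem says that $1/\det(I-H)=\sum c(m)H^m$, summed over $m$ with equal in-degree and out-degree at each vertex. Hence $q(m')\le c(m')\le c(m)$ for $m'\le m$.

On a component of $m$ that is not a single cycle, a family $\sigma\le m$ is determined by its exits from the vertices with $d_x\ge2$. So there are at most $2^{\#m}\prod_x3^{(d_x-1)^+}$ such families, where $\#m$ counts components. Now $|b(m)|\le\sum_{\sigma\le m}q(m-\sigma)$. Use this once as it stands and once with $q\le c(m)$. By \eqref{mono},
\[
|b(m)|^2\,\E|H^m|^2\le2^{\#m}\,\w(d)\,S^m\sum_{\sigma\le m}q(m-\sigma).
\]

Expand $q$ as a sum over collections of short loops, and treat the short cycles of $\sigma$ as further loops. This doubles the mass of each loop. Absorbing $2^{\#m}$ doubles it again and leaves a factor $2$ for each long cycle. Therefore $\E|P_i|^2$ is at most the sum in Lemma \ref{birthday}, with each term multiplied by
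\begin{equation}\label{soup}
\sum_r\frac{(4e^2)^r}{r!}\sum_{\omega_1,\dots,\omega_r}\w(d)\prod_j\frac{S^{\omega_j}}{|\omega_j|}.
\end{equation}
Here the $\omega_j$ are short, $d$ counts the visits of $\sigma$ and of all the loops, and the total size is at most $\ell$. Also, every $\omega_j$ meets $\sigma$ or another loop.

{\bf Step 2: The sum \eqref{soup} is at most $2$.} Each such collection can be built from $\sigma$ by moves of two kinds. The first adds a loop that meets the current configuration. The second adds a loop disjoint from it, followed by a loop meeting the new one.

Root a loop at a vertex $x$ that it visits. By Lemma \ref{khas} with $T=K$, the loops through $x$, weighted by the factor by which they change $\w$, have total mass at most $2(1+6\kappa d_x)\vartheta(K)$. So moves of the first kind have total weight at most $C\ell\vartheta(K)$.

In a move of the second kind, the loop following $\omega$ contributes at most $C|\omega|\vartheta(K)$. The factor $|\omega|$ cancels the denominator in the mass of $\omega$. So these moves have total weight at most $Cn\vartheta(K)^2$.

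The two totals add up to at most $1/2$. The factor $1/r!$ lets us keep just one ordering of each collection. Hence \eqref{soup} is at most $\sum_j2^{-j}=2$.

{\bf Step 3: The bound for $U_i$.} Its coefficients are nonnegative and at most $c(m)$. So $\E|U_i|^2$ is bounded by a sum of the form \eqref{soup}, over loops of length in $[K/2,K)$ with no intersection condition. Each added loop contributes at most
\[
\frac CK\sum_x(1+6\kappa d_x)\vartheta(K)\le\frac{Cn\vartheta(K)}K\le C\Lambda .
\]
Keeping the factor $1/r!$ gives $e^{C\Lambda}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
For real $R\le L$, Jensen's formula and rotation invariance give
\[
J(R):=\E\log|p(e^{R/L})|=\E\sum_j\big(\log|z_j|+R/L\big)^+,
\]
where the $z_j$ are the eigenvalues. The left side of \eqref{intensity} is at most $J(1-u)/2\pi$, and it is always $O(L)$. So it suffices to prove $J(R)\le C(1+R^2)$ for $0\le R\le L$, and $J(R)\le Ce^{cR}$ for $R\le0$.

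Let $I$ be the largest $i\ge1$ with $\Lambda_i\ge\Lambda_*(1+R^+)$, or $I=0$ if there is none. For $1\le i\le I$ we have $P_{i-1}U_i=P_i+E_i$, where $E_i$ is the part of the product of degree greater than $\ell_i$.

By Kolmogorov's theorem \cite{Duren}, the Riesz projection is bounded from $L^1$ to $L^{1/2}$ on a circle. Apply it at radius $e^{R'/L}$, with $R'=c_1\Lambda_i$. Since $E_i$ is divisible by a power of $z$ greater than $\ell_i$, we gain when we pass to the smaller radius $e^{R/L}$. With Cauchy--Schwarz and Lemma \ref{L2},
\[
\|E_i(e^{R/L})\|_{1/2}\le Ce^{-(R'-R)c_0\Lambda_i+C\Lambda_i+CR'^2}\le e^{-c\Lambda_i^2-c_0\Lambda_iR^-}.
\]
For the last step, choose $c_1$ small and then enlarge $\Lambda_*$.

Telescoping gives
\[
p\,U_1\cdots U_I=P_I+\sum_{i=1}^IE_iU_{i+1}\cdots U_I .
\]
Since $U_i(0)=1$, the circular means of $\log|U_i|$ are nonnegative. Hence, at $z=e^{R/L}$,
\[
J(R)\le\E\log(1+|P_I-1|)+\sum_{i=1}^I\E\log(1+|E_iU_{i+1}\cdots U_I|).
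\]
Use $\log(1+x)\le x^s/s$ with $1/s=2+I-i$, H\"older's inequality, and $\prod_{l>i}\|U_l\|_1\le e^{C\Lambda_i}$. The $i$-th term is at most $s^{-1}\exp(-s(c\Lambda_i^2+c_0\Lambda_iR^-))$. Since $\Lambda_i\ge2^{(I-i)/2}$, these terms sum to at most $Ce^{-cR^-}$.

By the choice of $I$, we have $\Lambda_I\le C(1+R^+)$. For $R\ge0$, Lemma \ref{L2} bounds the first term by $C(1+R^2)$. For $R\le0$, the polynomial $P_I-1$ has only degrees at least $K_I\ge cL$. So $\E|P_I-1|^2\le Ce^{cR}$, which completes the proof.
\end{proof}

\subsection{Analytic statistics determine the limit}
\begin{lem}\label{determine}
Let $\Xi_n$ be point processes satisfying \eqref{intensity} uniformly. Then $\Xi_n$ converges if and only if all joint laws of the variables $\int\hat\psi\,d\Xi_n$ converge. The limiting laws are then those of $\int\hat\psi\,d\Xi$, where $\Xi$ is the limit. They determine the law of $\Xi$ among processes satisfying a bound of the form \eqref{intensity}.
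\end{lem}
\begin{proof}
The sequence is tight, and its limit points inherit \eqref{intensity} up to constants. Put
\[
\Omega_t=\{\Re\zeta\le t+\tfrac2c\log(2+|\Im\zeta|)\}.
\]
With probability $1-O(e^{-ct})$, all points lie in $\Omega_t$. On $\Omega_t$, integration by parts gives $|\hat\psi(\zeta)|\le C_{t,A}(1+|\zeta|)^{-A}$ for every $A$. The expected number of points with $|\zeta|\le\rho$ is $O(\rho^3)$. So the integrals converge jointly along any convergent subsequence.

It remains to prove uniqueness. Consider two configurations that lie in some $\Omega_t$ and integrate $(1+|\zeta|)^{-4}$. Let $\nu$ be their difference. Suppose $\int\hat\psi\,d\nu=0$ for all derivatives $\psi$ of all convolution powers of a given $\psi_0$. With $g=\hat\psi_0$, this says $\int\zeta^jg^k\,d\nu=0$ for $j\ge0$ and $k\ge1$.

The meromorphic function $s\mapsto\int\zeta^jg(1-sg)^{-1}d\nu$ then vanishes. Its residues give $\int_{\{g=v\}}\zeta^j\,d\nu=0$ for every $v\ne0$ and every $j$. Each of these level sets contains finitely many atoms. So $\nu=0$ on $\{g\ne0\}$.

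Let $\psi_0$ run through a sequence approximating the point mass at $1$. Then $g\to e^\zeta$, and hence $\nu=0$. So countably many of the integrals define an injective Borel map on such configurations. By the Lusin--Souslin theorem, the law of the image determines the law of the configuration.
\end{proof}

\section{Proofs of Theorems \ref{thmA}--\ref{thmC}}\label{sec4}

Write $\hat s(p)=\sum_js(j)e^{ijp}$. By \eqref{band}, $s\le C/W$ everywhere, and $s\ge c/W$ on some interval of length $cW$. So for $|p|\le\pi$,
\begin{equation}\label{shat}
|\hat s(p)|\le1-c\min(W^2p^2,1),\qquad|\hat s(p)|\le C/(W|p|).
\end{equation}
Model A is forward, and it is regular with $K_0\asymp L$. In Model B, Fourier inversion gives $\vartheta(T)\le C(T/n+\sqrt T/W)$, for both $S$ and $\bar S$. So Model B is tame, and regular with $K_0=1$. By Proposition \ref{compare}, we may compute the limit of $\E\Phi$ with Gaussian entries.

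We may also replace $n$ by any $n'\le n$ with $n-n'=o(L)$, keeping $s$ and $L$. Extend the profile on $\Z_{n'}$ by zeros. By \eqref{band}, it differs from the old one by $O(n-n')$ in the sum of absolute values of entries. The segment between them is forward in Model A, and tame by Lemma \ref{convex} in Model B. So \eqref{crude} applies.

Suppose now $n=MN$, and divide $\Z_n$ into $M$ blocks of $N$ consecutive sites. A profile that commutes with translation by $N$ preserves the fibers
\[
\mathcal H_j=\{u:u(x+N)=e^{2\pi ij/M}u(x)\},\qquad-M/2<j\le M/2 .
\]
Let $b_j\in\mathcal H_j$ be a unit vector that is constant on blocks. Indices $1$ and $2$ will refer to $\C b_j$ and to its orthogonal complement in $\mathcal H_j$. We use the following lemma in both models.

\begin{lem}\label{block}
On $\mathcal H_j$, let $\cE_t=(1-t)\cE^0+t\cE^1$, where $\cE^1$ is block diagonal with $\cE^1_{22}=L$. Let $\lambda\le L$, $\omega\le C\lambda$ and $\omega^2\le Cm\lambda$. Suppose that $|(\cG_t)_{11}|\le C/m$ for all $t$, and that
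\begin{equation}\label{blockhyp}
\|\cE^0_{12}\|+\|\cE^0_{21}\|\le C\omega,\qquad\Re\cE^0_{22}\ge c\lambda,\qquad\|\cE^0_{22}-L\|_{\HS}\le CL .
\end{equation}
Then
\[
\|\dot\cG_t\|_{\HS}\le C\frac{|\cE^1_{11}-\cE^0_{11}|}{m^2}+C\Big(1+\frac{\omega^2}{m^2}\Big)\frac L{(\lambda+tL)^2}.
\]
\end{lem}
\begin{proof}
Put $\rho=\lambda+tL$. Then $\|(\cE_t)_{22}^{-1}\|\le C/\rho$. Block inversion gives $\|\cG_{12}\|+\|\cG_{21}\|\le C\omega/(m\rho)$ and $\|\cG_{22}\|\le C/\rho$. So the first block row and column of $\cG$ have norm at most $C/m$, and the second have norm at most $C(1+\omega/m)/\rho$. Insert these bounds in $\dot\cG=-\cG\dot\cE\cG$, and use $\rho\le2L$.
\end{proof}

Let $S^0$ be a band profile with $M\ge cn/W$. On $\mathcal H_j$ its eigenvectors are the plane waves of frequency $k\equiv j$ modulo $M$. The wave $k=j$ makes an angle $O(|j|/M)$ with $b_j$, and their overlap is at least $2/\pi$. By \eqref{shat}, the other eigenvalues have modulus at most $1-c$ and are square summable, uniformly. So for any $\lambda\asymp L$ with $\lambda\le L$, \eqref{blockhyp} holds with $\omega=\lambda|j|/M$. Moreover
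\begin{equation}\label{eleven}
\cE^0_{11}=1+\mu\Psi^0(j)+O(\lambda j^2/M^2),
\end{equation}
where $\Psi^0(j)=L(1-\hat s(2\pi j/n))$ is the eigenvalue of $L(I-S^0)$ at frequency $j$.

\subsection{Proof of Theorem \ref{thmA}}
{\bf Step 1: The reference profile.} Take integers $a,b\le\log n$ with $a/b\to\gamma$. Put $k=\lceil\sqrt{n/ab}\rceil$, and let $i\ge0$ be minimal with $ab(k^2-i^2)\le n$. Then $M=a(k+i)$ and $N=b(k-i)$ satisfy $M/N\to\gamma$ and $0\le n-MN=o(L)$. So we may assume $n=MN$. Note that $N/\mathfrak m_n\to1$.

Let $S^0$ be the band profile. Let $S^1_{xy}=1/N$ when $y$ lies in the block after that of $x$, and $S^1_{xy}=0$ otherwise. The Gaussian matrix with profile $S^1$ is the cyclic linearization of a product of $M$ Ginibre matrices. It is regular, and $M/L\to\sqrt\gamma$. By \eqref{LWker}, its points $\sqrt\gamma\,\zeta+\gamma/4$ converge to $\mathrm{LW}_\gamma$.

{\bf Step 2: Comparison.} The segment $S_t$ is forward. Put $\theta=2\pi j/M$. We have $\cE^1_{11}=L(1-\mu e^{i\theta})$. By \eqref{eleven}, both $\cE^0_{11}$ and $\cE^1_{11}$ equal
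\[
1-iL\theta(1+o(1))+O(L\theta^2).
\]
The Schur complement $1/(\cG_t)_{11}$ differs from $(\cE_t)_{11}$ by $O(L\theta^2)$. So for $|\theta|\le\theta_0$, with $\theta_0$ a small constant, its modulus is at least $c(1+|j|)$. For $|\theta|>\theta_0$ we have $\Re\cE_t\ge cL$ on the whole fiber.

Thus Lemma \ref{block} applies with $\lambda=L$ and $m=1+|j|$. It gives
\[
\|\dot\cG_t\|_{\HS}^2\le\sum_j\Big(\frac{o(1)}{1+|j|}+\frac CL\Big)^2=o(1).
\]
By \eqref{fine}, $Z(S^0)-Z(S^1)\to0$. Proposition \ref{count} and Lemma \ref{determine} finish the proof. \qed

\subsection{Proof of Theorems \ref{thmB} and \ref{thmC}}
{\bf Step 1: Coarse profiles.} Put $\Psi(j)=2\pi^2\delta j^2-2\pi i\alpha j$. In Model B, $\Psi^0(j)\to\Psi(j)$ for each $j$, and $|\Psi^0(j)|\le C\min(j^2,L)$.

Let $J_N$ denote the $N\times N$ matrix with all entries $1/N$. For $M$ dividing $n$, with $\lambda=\lambda_M\le L/2$, define
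\[
\mathcal A_M=\lambda(I-Q_M),\qquad S^{(M)}=(I-\mathcal A_M/L)\otimes J_{n/M}.
\]
Let $\Psi_M(j)$, $|j|\le M/2$, be the eigenvalues of $\mathcal A_M$. The rounding in $Q_M$ preserves the mean and adds $O(1)$ to the variance. The step has probabilities at least $c\sqrt\lambda/M$ on an interval of length $M/\sqrt\lambda$. Hence, for large $M$,
\begin{gather}
|\Psi_M(j)-\Psi(j)|\le C\big(\lambda j^2/M^2+|j|^3\lambda^{-1/2}\big),\label{symb1}\\
c\min(j^2,\lambda)\le\Re\Psi_M(j)\le|\Psi_M(j)|\le C\min(j^2,\lambda).\label{symb2}
\end{gather}
By Fourier inversion, the symmetrization of $S^{(M)}$ satisfies
\[
L\vartheta(uL)\le C\big(\sqrt u+\min(Mu,M^{-1/2})\big)\le Cu^{1/3},\qquad u\le1 .
\]
By Lemma \ref{convex}, all segments between these profiles and the band profile are uniformly tame.

{\bf Step 2: Reduction to $B$ blocks.} Let $M_*$ be the largest power of two with $\lambda_{M_*}\le L/2$. Since $M_*\asymp n^{1/3}=o(L)$, we may assume that $M_*$ divides $n$.

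Take $S^1=S^{(M)}$. Let $S^0$ be the band profile if $M=M_*$, and let $S^0=S^{(2M)}$ if $M<M_*$. In the second case \eqref{blockhyp} and \eqref{eleven} still hold, with $\lambda=\lambda_M$, $\omega=\lambda|j|/M$ and $\Psi^0=\Psi_{2M}$. To see this, note that $S^{(2M)}$ acts in $\mathcal H_j$ only on the plane of functions constant on half-blocks. This plane contains $b_j$, and $\|\cE^0\|\le C\lambda$ on it. One eigenvector makes an angle $\pi|j|/2M$ with $b_j$. The other has frequency at least $M/2$ in modulus, so \eqref{symb2} bounds the real part of its eigenvalue below by $c\lambda$.

In both cases $\Re\cE_t\ge cm_j$ on $\mathcal H_j$, where $m_j=1+\min(j^2,\lambda)$. Apply Lemma \ref{block}, integrate in $t$, and sum over $j$. Since $\sum_jj^2/m_j^2\le C$, we get
\[
|Z(S^0)-Z(S^1)|\le C\sum_j\frac{|\Psi^0(j)-\Psi_M(j)|}{m_j^2}+CM^{-1/2}.
\]
For $M=M_*$ this tends to zero, because each term does and the $j$-th term is at most $C/m_j$. For $M<M_*$ it is $O(M^{-1/2})$: use \eqref{symb1} for $j^2\le\lambda$ and \eqref{symb2} for the rest. Summing over dyadic $M$ gives, for a large power of two $B$,
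\begin{equation}\label{toB}
\limsup_{n\to\infty}|Z(S)-Z(S^{(B)})|\le CB^{-1/2}.
\end{equation}

{\bf Step 3: From blocks to products.} Fix $B$, let $h$ be small depending on $B$, and put $r=\lfloor hL\rfloor$. Remove fewer than $r$ vertices from each block, so that its size becomes $rN$ for an integer $N$. By \eqref{crude} this changes $Z$ by $O_B(h)$. Label the vertices by $\Z_B\times\Z_r\times\{1,\dots,N\}$, and call the second coordinate the layer.

We deform the profile twice. Along both paths the layer coordinate alone gives $\vartheta(T)\le(1+2T/r)/N$. So $L\vartheta(uL)\le CB(h+u)$, and the paths are tame, with constants depending on $B$.

First move from $(I-\mathcal A_B/L)\otimes J_r\otimes J_N$ to the profile in which $J_r$ is replaced by the cyclic shift. The eigenvalues that change are $t\varpi(1-\Psi_B(j)/L)$, where $\varpi\ne1$ is an $r$-th root of unity. Since $|1-\varpi|\ge4/r$ dominates $\lambda_B/L$,
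\[
\int_0^1\|\dot\cG_t\|_{\HS}\,dt\le\frac{C_B}L\int_0^1\Big(\sum_{\varpi\ne1}(1-t+|1-\varpi|)^{-4}\Big)^{1/2}dt\le C_Bh .
\]

Next move all jumps between blocks to one layer. Give the link out of layer $i$ the kernel $I-\epsilon_i\mathcal A_B/L$, where $(\epsilon_i)$ moves linearly from $(1,\dots,1)$ to $(r,0,\dots,0)$. At frequency $j\in\Z_B$, the matrix $\mu S_t$ is a weighted cyclic shift. Its weights $\mu(1-\epsilon_i\Psi_B(j)/L)$ have modulus at most $\mu$.

Each entry of $L\cG_t$ is a partial product of these weights, divided by one minus their full product. The denominator has modulus at least $1-\mu^r\ge ch$. Partial products have derivative $O_B(h)$. The full product has derivative $O_B(h^2)$, because $\sum_i\dot\epsilon_i=0$. So the entries of $L\dot\cG_t$ are $O_B(1)$, and $\|\dot\cG_t\|_{\HS}\le C_Bh$.

Call the final profile $S^{(B,h)}$. We have shown that
\begin{equation}\label{toh}
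\limsup_{n\to\infty}|Z(S^{(B)})-Z(S^{(B,h)})|\le C_Bh .
\end{equation}

{\bf Step 4: The limit $n\to\infty$.} For the Gaussian matrix with profile $S^{(B,h)}$,
\[
f_\psi=\frac rL\sum_m\psi(mr/L)\Tr\mathbf T^m,\qquad\mathbf T=G\,\mathrm{diag}(\Pi_b)_{b\in\Z_B}.
\]
Here $G$ is Gaussian with profile $(I-r\mathcal A_B/L)\otimes J_N$. The $\Pi_b$ are independent products of $r-1$ Ginibre matrices, and $r/N\to Bh^2$. The blocks of $G$ are unitarily invariant. So we may take $\mathbf T$ in the form \eqref{Tdef}, with $r/L$ in place of $h$ in $P$, and with $\pi^{(b)}$ the eigenvalues of $\Pi_b^*\Pi_b/N$.

By successive QR decompositions, $\Pi_b$ has the singular values of a product of independent upper triangular matrices. Deleting the first $A$ rows leaves the product of their lower right corners. Each corner $Y$ satisfies $\E Y^*Y=(1-A/N)I$. Hence
\[
\E\sum_{a>A}\pi^{(b)}_a\le(1-A/N)^{r-1}.
\]
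Together with the convergence from \cite{LWW}, this shows that $\pi^{(b)}$ converges in distribution in $\ell^1$.

Given the $\pi^{(b)}$, the terms of $\Tr\mathbf T^m$ that use an index $a>A$ have second moment at most
\[
C_m\Big(\sum_{b,a}\pi^{(b)}_a\Big)^{m-1}\sum_{b,\,a>A}\pi^{(b)}_a .
\]
Only boundedly many $m$ occur. So the $f_{\psi_i}$ converge jointly to the variables on the left in Theorem \ref{thmC}.

By \eqref{toh}, $Z(S^{(B)})$ converges, and its limit is obtained by letting $h\to0$. By \eqref{toB}, $Z(S)$ converges, and its limit is obtained by letting $B\to\infty$. This limit involves only $\delta$ and $\alpha$. The $f_\psi$ are tight by Lemma \ref{moments}. Proposition \ref{count} and Lemma \ref{determine} now give Theorem \ref{thmC} and the convergence in Theorem \ref{thmB}.

{\bf Step 5: The limit is new.} Take Gaussian entries. Keeping only the $k$ cyclic pairings in Wick's formula gives $\E|\Tr H^k|^2\ge k\Tr S^k$. By \eqref{shat}, for $k/L\to u>0$,
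\[
\Tr S^k\longrightarrow\sum_je^{-u\Psi(j)}=\sum_{m\in\Z}\frac{e^{-(m-\alpha u)^2/2\delta u}}{\sqrt{2\pi\delta u}}=:\mathfrak p(u).
\]
Traces of different powers are orthogonal, and $\E|f_\psi|^4\le C$. Therefore
\begin{equation}\label{lower}
\E\Big|\int\hat\psi\,d\Xi_{\delta,\alpha}\Big|^2\ge\int u|\psi(u)|^2\,\mathfrak p(u)\,du .
\end{equation}

For a Ginibre matrix, the determinantal formula gives
\[
\E|\Tr H^k|^2=n^{-k}\sum_{j=n-k}^{n-1}\frac{(j+k)!}{j!}\le ke^{k^2/n}.
\]
So for the Ginibre edge process the same second moment is at most $\int u|\psi|^2e^{u^2}du$. Since $\mathfrak p(u)\to\infty$ as $u\to0$, the two processes differ.

Finally, a configuration invariant under $\zeta\mapsto\zeta+ia$ has $\int\hat\psi\,d\Xi=0$ whenever $\psi$ is supported in $(0,2\pi/a)$, by Poisson summation. This contradicts \eqref{lower}. \qed

\section{Concluding remarks}\label{sec5}

\subsection{Crossovers}
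The kernel \eqref{LWker} tends to the Ginibre edge kernel, after rescaling, as $\gamma\to0$ \cite[Proposition 5.1]{LW}. The new family has the same endpoint.

\begin{prop}
For fixed $\alpha$, the process $\Xi_{\delta,\alpha}$ converges to the Ginibre edge process as $\delta\to\infty$.
\end{prop}
\begin{proof}
For $\delta\ge1$, realize Model B with $s$ uniform on an interval. Then $W\asymp\sqrt\delta\,n^{3/4}$, and tameness and regularity are uniform in $\delta$. The profile $J_n$ is also regular. The segment from $S$ to $J_n$ is tame by Lemma \ref{convex}.

Along this segment the eigenvalues with $j\ne0$ are $(1-t)\hat s(2\pi j/n)$. By \eqref{shat} and \eqref{fine},
\[
|Z(S)-Z(J_n)|\le\frac CL\sum_{1\le j\le n/W}\int_0^1\frac{dt}{(t+j^2W^2/n^2)^2}+\frac CL\sqrt{\frac nW}\le\frac C\delta+o(1).
\]
Let $n\to\infty$ and apply Lemma \ref{determine}.
\end{proof}

\subsection{Open questions}
Our results concern the edge only, and phase invariance of the entries is used throughout. We do not address the bulk part of the conjecture in \cite{LW}. We also have no closed formula for the correlation functions of $\Xi_{\delta,\alpha}$.

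\begin{que}
Does Theorem \ref{thmA} hold for two-sided bands with mean step of order $W\asymp\sqrt n$? Relatedly, does $\Xi_{\delta,\alpha}$, rescaled as in that theorem, tend to $\mathrm{LW}_{1/\alpha^2}$ as $\delta\to0$ with $\alpha>0$ fixed?
\end{que}

\begin{que}
What is the bulk limit in Model A, and how is it related to the crossover process of \cite{Han2}?
\end{que}

\begin{que}
Do Theorems \ref{thmA}--\ref{thmC} extend to entries without phase invariance? What are their real analogues?
\end{que}

\begin{thebibliography}{99}
\bibitem{BCG} C. Bordenave, D. Chafa\"i and D. Garc\'ia-Zelada, Convergence of the spectral radius of a random matrix through its characteristic polynomial, Probab. Theory Related Fields 182 (2022), 1163--1181.
\bibitem{BS} A. Borodin and C. D. Sinclair, The Ginibre ensemble of real random matrices and its scaling limits, Comm. Math. Phys. 291 (2009), 177--224.
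\bibitem{CES} G. Cipolloni, L. Erd\H{o}s and D. Schr\"oder, Edge universality for non-Hermitian random matrices, Probab. Theory Related Fields 179 (2021), 1--28.
\bibitem{DR} D. Dubhashi and D. Ranjan, Balls and bins: a study in negative dependence, Random Structures Algorithms 13 (1998), 99--124.
\bibitem{Duren} P. L. Duren, Theory of $H^p$ Spaces, Academic Press, 1970, Chapter 4.
\bibitem{EKYY} L. Erd\H{o}s, A. Knowles, H.-T. Yau and J. Yin, Delocalization and diffusion profile for random band matrices, Comm. Math. Phys. 323 (2013), 367--416.
\bibitem{HL} W. Hachem and M. Louvaris, On the spectral radius and the characteristic polynomial of a random matrix with independent elements and a variance profile, arXiv:2501.03657.
\bibitem{Han1} Y. Han, The circular law for non-Hermitian random band matrices: optimal bandwidth, periodic profile and discrete law, arXiv:2609.01295.
\bibitem{Han2} Y. Han, Poisson and Ginibre statistics for non-Hermitian Gaussian block band matrices, arXiv:2612.04018.
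\bibitem{HS} Y. Han and Z. Song, A new second-moment method for spectral measures of inhomogeneous non-Hermitian random matrices, arXiv:2611.25547.
\bibitem{Kh} R. Z. Khas'minskii, On positive solutions of the equation $\mathfrak Au+Vu=0$, Theory Probab. Appl. 4 (1959), 309--318.
\bibitem{LWW} D.-Z. Liu, D. Wang and Y. Wang, Lyapunov exponent, universality and phase transition for products of random matrices, Comm. Math. Phys. 399 (2023), 1811--1855.
\bibitem{LW} D.-Z. Liu and Y. Wang, Phase transitions for infinite products of large non-Hermitian random matrices, arXiv version of December 2019.
\bibitem{LZ} D.-Z. Liu and G. Zou, Edge universality for inhomogeneous random matrices II: Markov chain comparison and critical statistics, arXiv:2604.20215.
\bibitem{SS} M. Shcherbina and T. Shcherbina, Characteristic polynomials of non-Hermitian random band matrices near the threshold, arXiv:2604.15355.
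\bibitem{Sodin} S. Sodin, The spectral edge of some random band matrices, Ann. of Math. 172 (2010), 2223--2251.
\end{thebibliography}

\end{document}
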